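# Endoscopic transfer for Galois symmetric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/F$ be a quadratic extension in characteristic zero, let $G$ be a semisimple $F$-group, and let $X=\mathrm{Res}_{E/F}G_E/G$ be the variety underlying the relative trace formula for Galois periods. We construct transfer factors between $X$ and the analogous varieties of the endoscopic groups of $G$. We then prove the transfer of orbital integrals over every local field, determine the image of the cuspidal transfer over $p$-adic fields, prove the fundamental lemma for the unit, and stabilize the regular elliptic terms. The group $G$ may be any simply connected or adjoint group without factors of outer type $A_{2n}$, or any special orthogonal group. It need not be quasi-split.

**MSC.** Primary 22E50; Secondary 11F70, 11F72.

**Keywords.** Relative endoscopy, transfer factor, Galois period, relative trace formula.

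## 1. Introduction

This article develops endoscopy for the relative trace formula of Galois periods. We first recall what such a theory consists of for groups.

**Review of the group case.** The elliptic terms of the Arthur–Selberg trace formula can be rewritten as stable terms for endoscopic groups. This requires transfer factors obeying a product formula [LS87], their descent to centralizers [LS90], and the transfer theorem and fundamental lemma for Lie algebras [Wa97, Wa06, Ng10]. Arthur [Ar96] determined the image of the transfer.

W.-W. Li [Li11; Li14, §5] carried this out for an object that is not a reductive group, namely the metaplectic group. Near each semisimple point, his transfer factor becomes a transfer factor on Lie algebras. The theory for Lie algebras then controls both the transfer and its adjoint, and hence the image. We apply this idea to a family of symmetric varieties.

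**Galois symmetric varieties.** The group $G$ acts by conjugation on
$$X=\{x\in \mathrm{Res}_{E/F}G_E : x\bar x=1\}.$$
Over a number field, consider the integral
$$\int_{G(F)\backslash G(\mathbb A)}\ \sum_{x\in X(F)}f(g^{-1}xg)\,dg .$$
Its spectral expansion involves the periods over $G$ of automorphic forms on $G(\mathbb A_E)$. This trace formula goes back to Jacquet and Lai [JL85]. The periods are expected to detect base change; see [Pr15].

Instability for Galois periods was studied in small rank in [LR00, AP06]. Leslie [Le24] has defined endoscopic varieties for symmetric varieties in general, obtained a pre-stabilization in many cases, and conjectured that these varieties play the part of endoscopic groups. To reach a stabilization one still needs transfer factors, a transfer theorem and a fundamental lemma.

Work on these questions has concentrated on the unitary Friedberg–Jacquet varieties [Le19, Le20, HL26]. For Galois pairs, C. Zhang [Zh13] pointed out that Lie algebra methods should apply, and local multiplicity formulas are compared in [BP18, BW23]. To my knowledge, none of the three ingredients was available for Galois varieties of general type.

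Our construction uses a piece of linear algebra modulo 2 that we call a *polarization* (§4.1). All groups named in the abstract have one. Write $X'$ for the Galois variety of an endoscopic group $G'$.

**Main Theorem.** *Let $G$ be a semisimple group with a polarization. For every endoscopic datum of $G$ there is an explicit transfer factor $\Delta(x',x)$ with the following properties.*

1. *Over any local field of characteristic zero, every $f\in C_c^\infty(X(F))$ has a transfer $f'\in C_c^\infty(X'(F))$* (Theorem 5.1.1).
2. *Over a $p$-adic field, the collective transfer is an isomorphism between the cuspidal spaces* (Theorem 5.2.1).
3. *In the unramified situation with $p$ large, $\mathbf 1_{X(\mathfrak o)}$ transfers to $\mathbf 1_{X'(\mathfrak o)}$* (Theorem 5.3.1).
4. *Over a number field, if $G$ satisfies the Hasse principle, the regular elliptic part of the relative trace formula is a finite linear combination of the stable elliptic terms of the varieties $X'$* (Theorem 6.1.1).
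5. *For $p$-adic $F$ and $E=F\times F$, the factor $\Delta$ is that of Langlands and Shelstad, up to a constant and a character* (Proposition 6.2.1).

**Main ingredients.** The slices of $X$ are Lie algebras, so the difficulty lies in defining $\Delta$ and proving that it descends. The group case cannot be quoted, for two reasons.

- A point of $X(F)$ is generally not a rational point of its own centralizer. So the term $\Delta_{\mathrm{III}}$ of [LS87] cannot be evaluated on it.
- New centralizers occur. For split $G_2$ and a field $E=F(\sqrt{-3})$, the subgroup $\mathrm{SL}_3$ is the centralizer of a point of $X(F)$ but of no element of $G(F)$.

We define $\Delta$ from the splitting invariant of [LS87], using the $a$-data $(\alpha(x)^{1/2}-\alpha(x)^{-1/2})/\tau$, where $E=F[\tau]$ and $\tau^2\in F$. For groups, such $a$-data appear in Kaletha's work [Ka22], where the square roots lead to double covers. Here the polarization removes the ambiguity of the square roots. No $\chi$-data are needed, and descent reduces to a computation in rank two.

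Three things are not treated. Groups of outer type $A_{2n}$ have no polarization; the same exception occurs for Steinberg's cross-section [St65]. At non-split places we prove the fundamental lemma only for the unit. We do not stabilize the singular or non-elliptic terms.

**Layout of this article.** Sections 2 and 3 review Galois varieties and endoscopy for Lie algebras. Section 4 defines the transfer factors and proves their descent. Section 5 contains the local theorems and Section 6 the global arguments.

**Conventions.** The field $F$ has characteristic zero and absolute Galois group $\Gamma$. The quadratic algebra $E=F[\tau]$, with $\tau^2\in F^\times$, is allowed to be split. Fix a homomorphism $E\to\bar F$ and put $\epsilon(\sigma)=\sigma(\tau)/\tau$.

Groups are identified with their $\bar F$-points. We write $H^x$ for a centralizer and $H_x$ for its identity component. An element $x$ is *strongly regular* if $H^x$ is a torus. Roots and their differentials have the same name.

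The class of a torsor $P$ under a commutative group $T$ is given by the cocycle $\lambda$ with $p=\lambda(\sigma)\sigma(p)$. For a torus $T$ over a local field, $\langle P,s\rangle$ is the Tate–Nakayama pairing of this class with $s\in\hat T^\Gamma$. Corresponding tori carry corresponding measures.

We often use the following fact [Ko82, Corollary 2.2].

**(K)** *If $H$ is quasi-split, every $\Gamma$-stable conjugacy class of embeddings of an $F$-torus as a maximal torus of $H$ contains an embedding defined over $F$.*

## 2. Review of Galois symmetric varieties

### 2.1. Stable conjugacy

For a connected reductive $F$-group $H$, put $X_H=\{x\in\mathrm{Res}_{E/F}H_E: x\bar x=1\}$ and $\mathfrak c_H=X_H/\!/H$. The map $E\to\bar F$ identifies $X_H(\bar F)$ with $H(\bar F)$, compatibly with conjugation. The Galois action becomes
$$\sigma*x=\sigma(x)^{\epsilon(\sigma)}.$$

If $x\in X_H(F)$ is semisimple, then $H^x$ is defined over $F$, and $x\in X_T(F)$ for every maximal $F$-torus $T$ of $H_x$. Two semisimple points $x$ and $hxh^{-1}$ of $X_H(F)$ are *stably conjugate* if $h$ can be chosen with $h^{-1}\sigma(h)\in H_x$ for all $\sigma$.

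**Lemma 2.1.1.** *Let $x_0\in X_H(F)$ be semisimple, and fix a class of inner twists from a quasi-split group $H^*$ to $H$. There are $x_0^*\in X_{H^*}(F)$ and a twist $\xi$ in this class such that $I^*=H^*_{x_0^*}$ is quasi-split, $\xi(x_0^*)=x_0$, and $\xi^{-1}\sigma(\xi)\in\mathrm{Ad}(I^*)$ for all $\sigma$.*

*Proof.* Put $I=H_{x_0}$. Let $T_0$ be the torus of a rational Borel pair in the quasi-split inner form of $I$. We get an embedding $i:T_0\to I$ whose $I$-conjugacy class is $\Gamma$-stable. Since $x_0$ is central in $I$, we may view it in $X_{T_0}(F)$.

By (K), $i=\xi\circ i^*$ for some twist $\xi$ and some $F$-embedding $i^*$. Put $x_0^*=i^*(x_0)$. As $\sigma(i)$ is $I$-conjugate to $i$, we have $\xi^{-1}\sigma(\xi)\in\mathrm{Ad}(I^*)$. The torus $i^*T_0$ has a $\Gamma$-stable positive system in $I^*$, so $I^*$ is quasi-split. ∎

In particular, if $H$ is quasi-split, every stable semisimple class contains a point with quasi-split connected centralizer.

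### 2.2. Semisimple descent

Let $F$ be local. For strongly regular $x\in X_H(F)$ with centralizer $T$, put
$$O(x,f)=\big|\det(1-\mathrm{Ad}\,x\mid\mathfrak h/\mathfrak t)\big|^{1/2}\int_{T(F)\backslash H(F)}f(h^{-1}xh)\,dh .$$
Let $SO(x,f)$ be the sum of these over the classes in the stable class of $x$. We use the same symbols for normalized orbital integrals on Lie algebras.

Let $x_0$ be semisimple and $I=H_{x_0}$. Call $Y\in\mathfrak i(F)$ *small* if its image in $\mathfrak i/\!/I$ is close to $0$. Then $x_0e^{\tau Y}\in X_H(F)$, and these points form a slice at $x_0$. Harish-Chandra descent, which applies through the slice theorem [AG09], gives the following.

- **(D1)** For $f\in C_c^\infty(X_H(F))$ there is $f^\flat\in C_c^\infty(\mathfrak i(F))$ with $O(x_0e^{\tau Y},f)=O(Y,f^\flat)$ for small $Y$.
- **(D2)** If $f^\flat$ is supported on small elements, there is $f$ supported on the $H(F)$-conjugates of the slice with
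$$O(x_0e^{\tau Y},f)=\sum_{h\in H^{x_0}(F)/I(F)}O(\mathrm{Ad}(h)Y,f^\flat).$$
- **(D3)** Let $x_1$ be geometrically conjugate to $x_0$, and let $Y,Y_1$ be small. An element of $H$ that conjugates $x_0e^{\tau Y}$ to $x_1e^{\tau Y_1}$ conjugates $x_0$ to $x_1$.

The next lemma is the analogue of [LS90, Lemma 2.2.A].

**Lemma 2.2.1.** *Let $\phi$ be a function on the rational points of an invariant dense Zariski open set of strongly regular elements of $X_H$. Assume that $\phi$ is supported over a compact subset of $\mathfrak c_H(F)$.*

*(i) Suppose that $\phi$ is $H(F)$-invariant, and that for every semisimple $x_0$ the function $Y\mapsto\phi(x_0e^{\tau Y})$ agrees with an orbital integral for small $Y$. Then $\phi=O(\cdot,f)$ for some $f$.*

*(ii) Suppose that $H$ is quasi-split and $\phi$ is stably invariant. Suppose also that, whenever $H_{x_0}$ is quasi-split, this function of $Y$ agrees with a stable orbital integral for small $Y$. Then $\phi=SO(\cdot,f)$ for some $f$.*

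*Proof.* We prove (ii). By a partition of unity, assume that $\phi$ is supported near one point $c_0\in\mathfrak c_H(F)$. Let $x_1,\dots,x_k$ represent the stable semisimple classes over $c_0$, with $I_i=H_{x_i}$ quasi-split. Put $\Xi_i=(H^{x_i}/I_i)(F)$.

There are finitely many classes of maximal tori $T$, and each map $X_T(F)\to\mathfrak c_H(F)$ is proper. So a strongly regular point $x$ near $c_0$ lies in the slice of a rational semisimple point over $c_0$. By (K) and (D3):

> (2.1) $x$ is stably conjugate to a point $x_ie^{\tau Y}$ for exactly one $i$, and the stable classes $Y$ that occur form one free orbit under $\Xi_i$.

Choose $f_i^\flat$ supported on small elements with $SO(Y,f_i^\flat)=\phi(x_ie^{\tau Y})$, and let $f_i$ be given by (D2). Then
$$SO(x_ie^{\tau Y},f_i)=\sum_{\gamma\in\Xi_i}SO(\gamma Y,f_i^\flat)=|\Xi_i|\,\phi(x_ie^{\tau Y}),$$
and $f_i$ contributes nothing near the other $x_j$. Take $f=\sum_i|\Xi_i|^{-1}f_i$.

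For (i), use the $H(F)$-classes over $c_0$, with $H^{x_i}(F)/I_i(F)$ in place of $\Xi_i$. ∎

## 3. Review of endoscopy

### 3.1. Endoscopic data

An endoscopic datum of $H$ provides a quasi-split group $H'$ and an element $s\in Z(\hat H')^\Gamma$. It also provides, for each maximal torus $T'$ of $H'$, an $H$-conjugacy class of *admissible* embeddings $j:T'\to H$. These classes are compatible with $\Gamma$ and with conjugation in $H'$. Through $j$, the coroots of $H'$ are the coroots $\alpha^\vee$ of $H$ with $\alpha^\vee(s)=1$.

One can arrange that $s$ is $\Gamma$-fixed over local fields, and over number fields when $H$ satisfies the Hasse principle. We write $\mathrm{Out}(H')$ for the group of outer automorphisms of the datum.

Write $x'\leftrightarrow x$ if $x\in X_H(F)$ is strongly regular, $x'\in X_{H'}(F)$, and $x=j(x')$ for an admissible $j$. This $j$ is unique. It is defined over $F$, because $\sigma(j)$ also sends $x'$ to $x$. Call $x'$ *$H$-regular* if its admissible images over $\bar F$ are strongly regular. The same notation is used on Lie algebras.

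### 3.2. Splitting torsors

Let $H$ be quasi-split, with an $F$-pinning $(B_0,T_0,(N_i))$. For a nonzero root vector $N\in\mathfrak h_\alpha$, put $n(N)=e^Ne^{-N_-}e^N$, where $N_-$ completes $N$ to an $\mathfrak{sl}_2$-triple. Thus $n(cN)=\alpha^\vee(c)n(N)$. Put $n_i=n(N_i)$.

Fix a maximal torus $T$. For Borel subgroups containing $T$, write $B\xrightarrow{\alpha}B'$ if $\alpha$ is simple for $B$ and $B'=s_\alpha B$. The root $\alpha$ then corresponds to an index $i$.

Let $a$ be a function from the roots to $\bar F^\times$ with $a_{-\alpha}=-a_\alpha$. Define $P_T^H(a)$ to be the set of families $(g_B)$ in $H$ such that $g_B$ conjugates $(B_0,T_0)$ to $(B,T)$ and
$$g_{B'}=\alpha^\vee(a_\alpha)\,g_B\,n_i=n\big(a_\alpha\mathrm{Ad}(g_B)N_i\big)\,g_B\qquad\text{for }B\xrightarrow{\alpha}B'.\tag{3.1}$$
These conditions are consistent, since the $n_i$ satisfy the braid relations and $n_i^2=\alpha_i^\vee(-1)$. So $P_T^H(a)$ is a $T$-torsor.

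If $T$ is defined over $F$ and $a$ is $\Gamma$-equivariant, then $\Gamma$ acts by $(\sigma g)_{\sigma B}=\sigma(g_B)$. The class of $P_T^H(a)$ is the image in $H^1(F,T)$ of the splitting invariant of [LS87, §2.3].

### 3.3. Results for Lie algebras

Let $F$ be local. Let $\Delta_{\mathfrak h}$ be the transfer factor for Lie algebras, without $\Delta_{\mathrm{IV}}$. It has absolute value one and is defined up to a constant. Put $\mathfrak D(T,H)=\ker[H^1(F,T)\to H^1(F,H)]$.

**(L1)** [LS87, Wa97, Ko99] If $H$ is quasi-split and $Y$ has centralizer $T$, one may take
$$\Delta_{\mathfrak h}(Y',Y)=\langle P_T^H(a^Y),s\rangle,\qquad a^Y_\alpha=\alpha(Y).$$

**(L2)** [Ka16, §5.3] Realize $H$ as a rigid inner twist of a quasi-split $H^*$, and choose a refinement $\dot s$ of $s$. For admissible $F$-embeddings $j^*$ into $H^*$ and $j$ into $H$, one may take
$$\Delta_{\mathfrak h}(Y',jY')=\Delta_{\mathfrak h^*}(Y',j^*Y')\,\langle\mathrm{inv}(j^*,j),\dot s\rangle .$$
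Here the sign of the rigid invariant is chosen to agree with (L1).

**(L3)** For $f\in C_c^\infty(\mathfrak h(F))$, the function $Y'\mapsto\sum_{Y}\Delta_{\mathfrak h}(Y',Y)O(Y,f)$ agrees near $0$ with a stable orbital integral. This is [Wa97, Wa06, Ng10] for $p$-adic $F$. For archimedean $F$ it is Shelstad's theorem read through the exponential map; see [Sh82; MW16, Chapter I].

**(L4)** [Ar96, proof of Lemma 3.4; Li14, Theorem 5.3.4] Let $F$ be $p$-adic and the datum elliptic. Let $b$ be a stable orbital integral on $\mathfrak h'(F)$ that vanishes at the non-elliptic elements near $0$. Then
$$Y\mapsto|\mathfrak D(H_Y,H)|^{-1}\sum_{Y'\leftrightarrow Y}\overline{\Delta_{\mathfrak h}(Y',Y)}\,b(Y')$$
agrees near $0$ with an orbital integral. The references assume that $b$ is equivariant under $\mathrm{Out}(H')$. Replacing $b$ by its equivariant average does not change the sum.

By the *unramified situation* we mean the following. The field $F$ is $p$-adic with integers $\mathfrak o$, we have $\tau^2\in\mathfrak o^\times$, the group $H$ is reductive over $\mathfrak o$, and (L1) is normalized by a pinning over $\mathfrak o$. Moreover, $p$ is large in terms of the root datum and the absolute ramification index of $F$. In particular, the exponential matches topologically nilpotent with topologically unipotent elements and preserves integrality. Over a number field, these conditions hold at almost all places.

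**(L5)** In the unramified situation, give $H(\mathfrak o)$ volume one. If $H'$ is unramified and $H'(\mathfrak o)$ has volume one, then $\mathbf 1_{\mathfrak h(\mathfrak o)}$ transfers to $\mathbf 1_{\mathfrak h'(\mathfrak o)}$ [Ng10, Wa06]. If $H'$ is ramified, its transfer vanishes on topologically nilpotent elements, by [Ko86, Proposition 7.5] and the exponential map.

## 4. Transfer factors

From now on $G$ is semisimple, $X=X_G$ and $X'=X_{G'}$.

### 4.1. Polarizations

Let $\Lambda$ be the cocharacter lattice in the based root datum of $G$.

**Definition 4.1.1.** A *polarization* is a $\Gamma$-equivariant endomorphism $M$ of $\Lambda/2\Lambda$ such that every simple root $\alpha$ satisfies one of the following, modulo 2:

- $M\alpha^\vee=\alpha^\vee$ and $\alpha\circ M=0$. We then call $\alpha$ *black*.
- $M\alpha^\vee=0$ and $\alpha\circ M=\alpha$. We then call $\alpha$ *white*.

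The colour is unique, since $\alpha$ and $\alpha^\vee$ are not both divisible by 2. Adjacent roots have different colours: order them so that $\langle\alpha,\beta^\vee\rangle=-1$ and compute $\langle\alpha,M\beta^\vee\rangle$ in two ways.

**Example 4.1.2.** If $G$ has no factor of outer type $A_{2n}$, its Dynkin diagram has a $\Gamma$-invariant colouring in which adjacent vertices differ. In terms of fundamental weights and coweights, take
$$M=\sum_{\alpha\text{ black}}\alpha^\vee\otimes\varpi_\alpha\quad(G\text{ simply connected}),\qquad M=\sum_{\alpha\text{ white}}\varpi_\alpha^\vee\otimes\alpha\quad(G\text{ adjoint}).$$
For an even special orthogonal group, $\Gamma$ acts trivially on $\Lambda/2\Lambda$. In the standard basis, take $Me_j=je_j+\sum_{k<j}e_k$. All these groups satisfy the Hasse principle.

Fix $M$. Each Borel pair $(B,T)$ transports it to an endomorphism $M_B$ of $T[2]$. For a simple root $\alpha$, either colour gives $s_\alpha Ms_\alpha=M+\alpha^\vee\otimes\alpha$. Therefore
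$$M_{B'}(z)=\alpha^\vee(\alpha(z))\,M_B(z)\qquad\text{for }B\xrightarrow{\alpha}B',\ z\in T[2].\tag{4.1}$$

### 4.2. The definition

Let $x\in X(F)$ be strongly regular with centralizer $T$. For $y\in T$, put
$$a_\alpha(y)=\tau^{-1}\big(\alpha(y)-\alpha(y)^{-1}\big).$$
Then, for $z\in T[2]$ and $\sigma\in\Gamma$,
$$a_{-\alpha}(y)=-a_\alpha(y),\qquad a_\alpha(yz)=\alpha(z)a_\alpha(y),\qquad\sigma(a_\alpha(y))=a_{\sigma\alpha}(\sigma*y).\tag{4.2}$$

Choose a regular $Y\in\mathfrak t(F)$. Let $C(x,Y)$ be the set of families $(t_{B,y})$ in $T$, indexed by the Borel subgroups $B\supset T$ and the square roots $y\in T$ of $x$, such that
$$t_{B',y}=\alpha^\vee\!\left(\frac{a_\alpha(y)}{\alpha(Y)}\right)t_{B,y}\quad\text{for }B\xrightarrow{\alpha}B',\qquad t_{B,yz}=M_B(z)\,t_{B,y}.$$
The first rule is consistent, because the fraction is even in $\alpha$ and a closed gallery crosses each wall equally often in both directions. The two rules commute by (4.1) and (4.2). With the action $(\sigma t)_{\sigma B,\sigma*y}=\sigma(t_{B,y})$, we obtain a $T$-torsor over $F$.

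**Definition 4.2.1.** Let $F$ be local and $x=j(x')$. Put
$$\Delta(x',x)=\Delta_{\mathfrak g}(j^{-1}Y,Y)\,\langle C(x,Y),s\rangle .$$

**Lemma 4.2.2.** *The factor $\Delta(x',x)$ is independent of $Y$. It depends only on the stable class of $x'$ and the class of $x$. Under stable conjugation of $x$ it transforms by the same character of $\mathfrak D(T,G)$ as $\Delta_{\mathfrak g}$. Formula* (L2) *holds for $\Delta$.*

*Proof.* The torsor $C(x,Y)$ depends only on $T$, its root data, $M$, $x$ and $Y$. So it is preserved by stable conjugation and by passage between inner forms. This gives everything except independence of $Y$, and reduces that assertion to quasi-split $G$.

For quasi-split $G$, let $P(x)$ be the set of families $(g_{B,y})$ such that
$$(g_{B,y})_B\in P_T^G(a(y))\ \text{ for each }y,\qquad g_{B,yz}=M_B(z)\,g_{B,y}.\tag{4.3}$$
The map $(t,g)\mapsto(t_{B,y}g_B)$ identifies $P(x)$ with the sum of the torsors $C(x,Y)$ and $P_T^G(a^Y)$. Hence
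$$\Delta(x',x)=\langle P(x),s\rangle,\tag{4.4}$$
which does not involve $Y$. ∎

### 4.3. Descent

Let $F$ be local. Let $x_0'\in X'(F)$ be semisimple, with $I'=G'_{x_0'}$ quasi-split. An *image* of $x_0'$ is a pair $(x_0,J)$ of the following kind.

- The point $x_0\in X(F)$ is semisimple. We put $I=G_{x_0}$.
- $J$ is a $\Gamma$-stable $I\times I'$-orbit of admissible embeddings of maximal tori of $I'$ that send $x_0'$ to $x_0$.

The roots of $I'$ are the roots $\alpha$ of $I$ with $\alpha^\vee(s)=1$. So $J$ makes $(I',s)$ an endoscopic datum of $I$.

**Theorem 4.3.1.** *There is a constant $c$ such that*
$$\Delta(x_0'e^{\tau Y'},x_0e^{\tau Y})=c\,\Delta_{\mathfrak i}(Y',Y)$$
*for all small $Y'\leftrightarrow Y$ with $x_0e^{\tau Y}$ strongly regular.*

*In the unramified situation, suppose that $x_0\in X(\mathfrak o)$ has finite order prime to $p$, and normalize $\Delta_{\mathfrak i}$ by an integral pinning. Then the formula holds for all topologically nilpotent $Y$, and $c=1$ if $I'$ is unramified.*

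*Proof.* **Step 1: reduction to quasi-split groups.** Take $x_0^*$ and $\xi$ from Lemma 2.1.1, and lift $\xi$ to a rigid inner twist. Its cocycle has values in $I^*$, so it also makes $I$ a rigid inner twist of $I^*$.

By (K), every $F$-embedding $j\in J$ has a counterpart $j^*$ in $I^*$. The element $\mathrm{inv}(j^*,j)$ is the same for $G$ and for $I$. By (L2) and Lemma 4.2.2, we may assume that $G$ and $I$ are quasi-split.

Let $T=I_Y$ and $x=x_0e^{\tau Y}$. We shall construct a $Z(I)$-torsor $\zeta$, independent of $T$ and $Y$, such that
$$P(x)=P_T^I(a^Y)+\zeta\quad\text{in }H^1(F,T).\tag{4.5}$$

**Step 2: removing the terms close to 1.** Let $R_I$ be the set of roots of $T$ in $I$. The square roots of $x$ are the elements $ye^{\tau Y/2}$ with $y^2=x_0$. For such $y$, put
$$a^\flat_\alpha(y)=\begin{cases}\alpha(y)\,\alpha(Y),&\alpha\in R_I,\\ a_\alpha(y),&\alpha\notin R_I.\end{cases}$$
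Note that $\alpha(y)=\pm1$ for $\alpha\in R_I$, so that (4.2) holds for $a^\flat$. With $\theta=\tau\alpha(Y)/2$, we have $a_\alpha(ye^{\tau Y/2})=b_\alpha a^\flat_\alpha(y)$, where
$$b_\alpha=\frac{\sinh\theta}{\theta}\quad(\alpha\in R_I),\qquad b_\alpha=\cosh\theta+\frac{\alpha(x_0)+1}{\alpha(x_0)-1}\sinh\theta\quad(\alpha\notin R_I).$$

The function $b$ is independent of $y$, even in $\alpha$, $\Gamma$-equivariant and close to $1$. Its square root $r$ near $1$ has the same properties. Multiply $g_{B,y}$ by $\prod_{\alpha>_B0}\alpha^\vee(r_\alpha)$. This gives an $F$-isomorphism from $P(x)$ to the torsor $P^\flat$ defined by (4.3) with $y^2=x_0$ and with $a^\flat$ in place of $a$.

**Step 3: an $I$-torsor.** For any Borel pair $(B_I,T)$ of $I$ over $\bar F$, let $Q(B_I,T)$ be the set of families $(g_{B,y})$ that obey the rules defining $P^\flat$ and are indexed by
$$B\supset T,\qquad B\cap I=B_I,\qquad y\in T,\qquad y^2=x_0.$$
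The chambers $B$ fill the convex chamber of $B_I$, and the walls between them belong to roots outside $R_I$. So $Q(B_I,T)$ is a $T$-torsor whose definition does not involve $Y$.

Let $Q$ be the disjoint union of these sets over all Borel pairs of $I$. The group $I$ acts simply transitively on $Q$: the element $hq$ has entry $hg_{B,y}$ at the index $(hBh^{-1},hyh^{-1})$. The group $\Gamma$ acts as in §4.2. Thus $Q$ is an $I$-torsor over $F$.

**Step 4: each point of $Q$ gives a pinning of $I$.** Let $q\in Q(B_I,T)$ and let $\beta$ be simple for $B_I$. Choose an index $(B,y)$ such that $\beta$ is simple for $B$, corresponding to $i$. Put $N=\mathrm{Ad}(g_{B,y})N_i\in\mathfrak g_\beta$, and
$$N_\beta(q)=\begin{cases}N,&\beta\text{ black for }B,\\ \beta(y)N,&\beta\text{ white for }B.\end{cases}$$
We claim that this is independent of the index.

Replacing $y$ by $yz$ multiplies $N$ by $\beta(M_B(z))$. This is $1$ in the black case and $\beta(z)$ in the white case. So $N_\beta(q)$ is unchanged.

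The possible $B$ correspond to the panels that tile the $\beta$-wall of the chamber of $B_I$. This wall is convex, so it suffices to compare $B$ and $B_1$ whose panels are adjacent. The roots vanishing on their common face form a system $R_2$ of rank two, with $R_2\cap R_I=\{\pm\beta\}$. A minimal gallery from $B$ to $B_1$ crosses the roots in $R_2^+\smallsetminus\{\beta\}$.

If a Weyl element sends one simple root to another, its Tits representative matches their pinning vectors [Sp98, Proposition 9.3.5]. By (3.1), passing to $B_1$ therefore multiplies $N$ by
$$\prod_{\alpha\in R_2^+\smallsetminus\{\beta\}}a_\alpha(y)^{\langle\beta,\alpha^\vee\rangle}.$$
Roots orthogonal to $\beta$ contribute $1$. Pair each other root $\alpha$ with $s_\beta\alpha$. Since $a_{s_\beta\alpha}(y)=\beta(y)^{\langle\alpha,\beta^\vee\rangle}a_\alpha(y)$, such a pair contributes $\beta(y)^{\langle\alpha,\beta^\vee\rangle\langle\beta,\alpha^\vee\rangle}$. The outcome is as follows.

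| Type of $R_2$ | Exponents | Product | Colour of $\beta$ |
|---|---|---|---|
| $A_1\times A_1$ | none | $1$ | unchanged |
| $A_2$ | $1$ | $\beta(y)$ | changed |
| $B_2$ | $2$ | $1$ | unchanged |
| $G_2$ | $1,3$ | $1$ | unchanged |

For the last column, note that $\beta$ moves to the adjacent vertex of the Dynkin diagram in type $A_2$, and keeps its vertex in the other types. This proves the claim.

Thus $q\mapsto(B_I,T,(N_\beta(q)))$ maps $Q$ to the set of pinnings of $I$. This map commutes with $I$ and with $\Gamma$. Let $\zeta$ be its fibre over the $F$-pinning used to define $\Delta_{\mathfrak i}$. It is a $Z(I)$-torsor over $F$.

**Step 5: crossing a wall of $I$.** Return to $T=I_Y$. Let $q\in Q(B_I,T)$ and $q'\in Q(s_\beta B_I,T)$, and take $(B,y)$ as in Step 4. The rule for $P^\flat$ across this wall is
$$q'_{s_\beta B,y}=n\big(\beta(y)\beta(Y)N\big)\,q_{B,y}.$$
Now $s_\beta y=yz$ with $z=\beta^\vee(\beta(y))$. By (4.1), $M_{s_\beta B}(z)=M_B(z)$. This equals $z$ if $\beta$ is black and $1$ if $\beta$ is white. In both cases the rule is equivalent to
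$$q'_{s_\beta B,\,s_\beta y}=n\big(\beta(Y)N_\beta(q)\big)\,q_{B,y}.$$
In terms of the action of $I$ on $Q$, it says that $q'=n(\beta(Y)N_\beta(q))\,q$.

This is the rule (3.1) for $I$. Hence, for $(h_{B_I})\in P_T^I(a^Y)$ and $q_0\in\zeta$, the points $h_{B_I}q_0$ fit together into a point of $P^\flat$. The resulting map $P_T^I(a^Y)\times\zeta\to P^\flat$ commutes with $\Gamma$, $T$ and $Z(I)$. This proves (4.5).

**Step 6: conclusion.** By (4.4) and (L1), the required formula holds with $c=\langle\zeta,s\rangle$. The pairing with $s\in Z(\hat I')^\Gamma$ factors through $H^1(F,I')$ [Ko86, Theorem 1.2]. The map $Z(I)\to I'$ depends only on $J$. So $c$ is independent of $T$.

In the unramified case, $\alpha(x_0)-1$ is a unit for $\alpha\notin R_I$. Thus $b_\alpha\equiv1$ modulo the maximal ideal for every topologically nilpotent $Y$. As $p$ is odd, Step 2 applies.

The numbers $a_\alpha(y)$ for $\alpha\notin R_I$ are units. So Steps 3 and 4 can be carried out over $\mathfrak o^{\mathrm{nr}}$, and $\zeta$ is given by an unramified cocycle in $Z(I)(\mathfrak o^{\mathrm{nr}})$. If $I'$ is unramified, its image in $H^1(F,I')$ is trivial by Lang's theorem. Then $c=1$. ∎

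## 5. Geometric transfer and its adjoint

In this section $F$ is local. For $f\in C_c^\infty(X(F))$ and $G$-regular $x'\in X'(F)$, put
$$f^{G'}(x')=\sum_{x\leftrightarrow x'}\Delta(x',x)\,O(x,f),$$
where $x$ runs over $G(F)$-classes.

### 5.1. Existence of transfer

**Theorem 5.1.1.** *There is $f'\in C_c^\infty(X'(F))$ with $SO(x',f')=f^{G'}(x')$ for all $G$-regular $x'$.*

*Proof.* We check the hypotheses of Lemma 2.2.1(ii). The support condition holds because $\mathfrak c_{G'}\to\mathfrak c_G$ is finite.

Fix $x_0'$ with $I'$ quasi-split. Its images form finitely many $G(F)$-orbits. The stabilizer of an image $(x_0,J)$ is $I(F)$. Indeed, an element of the stabilizer can be modified by $I$ so as to fix a given $j\in J$, and it then lies in the image of $j$.

Let $x'=x_0'e^{\tau Y'}$, with centralizer $T'$. The classes $x\leftrightarrow x'$ correspond to the admissible $F$-embeddings $j:T'\to G$ modulo $G(F)$. Sort these according to the image of $x_0'$ that they define. By (D1) and Theorem 4.3.1, for small $Y'$,
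$$f^{G'}(x_0'e^{\tau Y'})=\sum_{(x_0,J)}c(x_0,J)\sum_{Y\leftrightarrow Y'}\Delta_{\mathfrak i}(Y',Y)\,O(Y,f^\flat_{x_0}).$$
The outer sum is over the $G(F)$-orbits of images, and the inner sum is over $I(F)$-classes. By (L3), this agrees near $0$ with a stable orbital integral on $\mathfrak i'(F)$. ∎

Apply the same computation to the trivial datum of $G'$, with factor $1$. It shows that every stable orbital integral on $X'(F)$ descends near $x_0'$ to one on $\mathfrak i'(F)$.

### 5.2. Image of the cuspidal transfer

Let $F$ be $p$-adic. Call a strongly regular point *elliptic* if its centralizer is anisotropic. Let $\mathcal I_{\rm cusp}(X)$ be the space of functions $O(\cdot,f)$ that vanish at the non-elliptic points.

For an elliptic datum, let $S\mathcal I_{\rm cusp}(X',G)$ be the space of functions $b=SO(\cdot,f')$ with two properties:

- $b$ vanishes at the non-elliptic points;
- $\overline{\Delta(x',x)}\,b(x')$ is unchanged when $x'$ is moved by $\mathrm{Out}(G')$.

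**Theorem 5.2.1.** *The collective transfer*
$$\mathcal I_{\rm cusp}(X)\longrightarrow\bigoplus_{G'\ \rm elliptic}S\mathcal I_{\rm cusp}(X',G)$$
*is an isomorphism. Its inverse sends $b\in S\mathcal I_{\rm cusp}(X',G)$ to*
$$b^\vee(x)=\frac{1}{|\mathfrak D(G_x,G)|\,|\mathrm{Out}(G')|}\sum_{x'\leftrightarrow x}\overline{\Delta(x',x)}\,b(x'),$$
*where $x'$ runs over stable classes.*

*Proof.* We follow [Li14, §§5.2–5.3]. Anisotropic tori transfer to inner forms [Ko86, §10], so every elliptic $G$-regular $x'$ is related to some $x$.

For fixed elliptic $x$, consider the pairs $(G',x')$ with $x'\leftrightarrow x$. Modulo the free actions of the groups $\mathrm{Out}(G')$, they correspond bijectively to the characters of $\mathfrak D(G_x,G)$. This is a statement about admissible embeddings of tori, so it is the same as in [Ar96, §2]. By Lemma 4.2.2 and Fourier inversion, $b\mapsto b^\vee$ inverts the transfer at the level of functions on classes. It remains to show that $b^\vee$ is an orbital integral.

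Fix a semisimple $x_0\in X(F)$. Let $x_i'$ represent the stable semisimple classes of $X'(F)$ over the class of $x_0$, with $I_i'$ quasi-split. Put $b_i(Y')=b(x_i'e^{\tau Y'})$. By (2.1) and Theorem 4.3.1,
$$b^\vee(x_0e^{\tau Y})=\frac{1}{|\mathfrak D(T,G)|\,|\mathrm{Out}(G')|}\sum_{i,J}\frac{\overline{c(i,J)}}{|\Xi_i|}\sum_{Y'\leftrightarrow Y}\overline{\Delta_{\mathfrak i}(Y',Y)}\,b_i(Y').$$
Here $T=I_Y$, and $J$ runs over the orbits for which $(x_0,J)$ is an image of $x_i'$.

If $I_i'$ has no anisotropic maximal torus, then $b_i=0$. Otherwise $(I_i',s)$ is an elliptic datum of $I$, and $b_i$ is a germ of the kind considered in (L4). For anisotropic $T$, [Ko86, Lemma 10.2] gives
$$\frac{|\mathfrak D(T,I)|}{|\mathfrak D(T,G)|}=\frac{|H^1(F,G)|}{|H^1(F,I)|},$$
which is independent of $T$. So (L4) applies to each term, and Lemma 2.2.1(i) completes the proof. ∎

### 5.3. The fundamental lemma

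**Theorem 5.3.1.** *In the unramified situation, give hyperspecial subgroups volume one. Then $\mathbf 1_{X(\mathfrak o)}$ transfers to $\mathbf 1_{X'(\mathfrak o)}$ if $G'$ is unramified, and to $0$ otherwise.*

We use the topological Jordan decomposition, as in [Ha93]. A compact semisimple $x\in X_H(F)$ is uniquely a product $x_0e^{\tau Y}$, with $x_0\in X_H(F)$ of finite order prime to $p$ and $Y\in\mathfrak h_{x_0}(F)$ topologically nilpotent. Indeed, the two factors of $x$ in $H(E)$ are limits of powers of $x$, and $X_H(F)$ is closed and stable under taking powers.

**Lemma 5.3.2.** *Let $H$ be reductive over $\mathfrak o$. Let $x=x_0e^{\tau Y}$ be strongly regular with $x_0\in X_H(\mathfrak o)$, and put $I=H_{x_0}$. Then $Y_1\mapsto x_0e^{\tau Y_1}$ gives a bijection, preserving stabilizers, between*

- *the $I(\mathfrak o)$-orbits of elements of $\mathfrak i(\mathfrak o)$ stably conjugate to $Y$, and*
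- *the $H(\mathfrak o)$-orbits of points of $X_H(\mathfrak o)$ stably conjugate to $x$.*

*Proof.* We recall the standard facts about integral elements of order prime to $p$ [Ko86, §7; Ha93]. The centralizer $H^{x_0}$ is smooth over $\mathfrak o$, with reductive identity component and finite étale component group. The transporter between two geometrically conjugate such elements is a torsor under it. These facts can be checked over $\mathfrak o_E$, where $X_H$ becomes $H$.

Suppose that $hxh^{-1}\in X_H(\mathfrak o)$. Then $hx_0h^{-1}$ is integral. The coset $hI$ is a $\Gamma$-stable component of the transporter, so it extends to an $I$-torsor over $\mathfrak o$. By Lang's theorem it contains some $k\in H(\mathfrak o)$. Conjugating by $k^{-1}$ proves surjectivity.

Now let $k\in H(\mathfrak o)$ conjugate one $I$-conjugate of $x$ to another. Since $H^x\subset I$, we get $k\in I(F)\cap H(\mathfrak o)=I(\mathfrak o)$. This gives injectivity and the equality of stabilizers. ∎

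The orbital integral of $\mathbf 1_{X_H(\mathfrak o)}$ counts integral orbits, each weighted by the inverse volume of its stabilizer. The Weyl discriminants of $x$ and $Y$ have the same absolute value. So the lemma identifies any weighted sum of orbital integrals over the stable class of $x$ with the corresponding sum for $\mathbf 1_{\mathfrak i(\mathfrak o)}$ and $Y$.

*Proof of Theorem 5.3.1.* Both sides vanish unless $x'$ is compact. Write $x'=x_0'e^{\tau Y'}$. After stable conjugation, assume that $I'$ is quasi-split.

Suppose that $I'$ is unramified. Then $x_0'$ is an integral point of $X_{T_0}$, for an unramified maximal torus $T_0$ of $I'$. By Lang's theorem, the prescribed classes of embeddings of $T_0$ into $G'$ and into $G$ contain embeddings over $\mathfrak o$. So we may assume that $x_0'\in X'(\mathfrak o)$, and that it has an image with $x_0\in X(\mathfrak o)$.

Apply Lemma 5.3.2 on both sides, and Theorem 4.3.1 with $c=1$. The required identity becomes (L5) for $I$ and $I'$.

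Suppose that $I'$ is ramified, as it always is when $G'$ is ramified. Then the side of $X'$ vanishes, since an integral point of order prime to $p$ has unramified connected centralizer. If $x_0'$ has no integral image, the side of $X$ vanishes as well. If it has one, Lemma 5.3.2 and Theorem 4.3.1 express that side as a multiple of the transfer of $\mathbf 1_{\mathfrak i(\mathfrak o)}$ to $\mathfrak i'$. This is zero by (L5). ∎

## 6. Global arguments

### 6.1. Stabilization of the regular elliptic terms

Let $F$ be a number field, and assume that $G$ satisfies the Hasse principle. Write $[H]=H(F)\backslash H(\mathbb A)$ and use Tamagawa measures. Let $X(F)_{\rm ell}$ be the set of strongly regular points with anisotropic centralizer. For $f=\bigotimes f_v\in C_c^\infty(X(\mathbb A))$, put
$$I_{\rm ell}(f)=\int_{[G]}\sum_{x\in X(F)_{\rm ell}}f(g^{-1}xg)\,dg=\sum_{x\in X(F)_{\rm ell}/G(F)}\mathrm{vol}[G_x]\,O(x,f).$$
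For an elliptic datum, put
$$S_{\rm ell}(f')=\mathrm{vol}[G']\sum_{x'}SO(x',f'),\qquad\iota(G,G')=\frac{\mathrm{vol}[G]}{\mathrm{vol}[G']\,|\mathrm{Out}(G')|}.$$
Here $x'$ runs over the elliptic $G$-regular stable classes in $X'(F)$.

We recall the pre-stabilization for one torus [Ko86, §§6, 9; LS87, §6; KS99, §§6.4, 7.3]. Let $T$ be an anisotropic torus. Let $V$ be a $\Gamma$-stable class of embeddings of $T$ as a maximal torus of $G$, viewed as a homogeneous space over $F$. Fix a regular $Y\in\mathfrak t(F)$. Each $\kappa\in\hat T^\Gamma/Z(\hat G)^\Gamma$ determines an elliptic endoscopic group containing $T$.

The local factors for each datum can be normalized, independently of $T$ and by integral pinnings at almost all places, so that for all $\varphi\in C_c^\infty(V(\mathbb A))$,
$$\mathrm{vol}[T]\sum_{j\in V(F)/G(F)}O(j,\varphi)=\mathrm{vol}[G]\sum_\kappa\ \sum_{j\in V(\mathbb A)/G(\mathbb A)}\ \prod_v\Delta_{\mathfrak g,v}(Y,j_vY)\cdot O(j,\varphi).\tag{6.1}$$
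We use these normalizations in Definition 4.2.1.

Theorems 5.1.1 and 5.3.1 give transfers $f'=\bigotimes f_v'$. They can be taken to vanish unless $G'$ is unramified outside a fixed finite set. This leaves finitely many elliptic data.

**Theorem 6.1.1.** *We have*
$$I_{\rm ell}(f)=\sum_{G'\ \rm elliptic}\iota(G,G')\,S_{\rm ell}(f').$$

*Proof.* A strongly regular elliptic point of $\mathfrak c_G(F)$ determines $T$, $V$ and a point $x\in X_T(F)$. The map $j\mapsto j(x)$ is an $F$-isomorphism from $V$ onto the corresponding fibre of $X$. Apply (6.1) to the restriction of $f$ to this fibre.

The torsor $C(x,Y)$ is defined over the number field. Hence $\prod_v\langle C(x,Y),s\rangle_v=1$ by Tate–Nakayama reciprocity, and
$$\prod_v\Delta_{\mathfrak g,v}(Y,j_vY)=\prod_v\Delta_v(x',j_vx),$$
where $x'$ is the image of $x$ in $X'(F)$. The Weyl discriminants disappear by the product formula. So the term of $\kappa$ in (6.1) is $\mathrm{vol}[G]\,SO(x',f')$.

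Finally, each pair consisting of a point of $\mathfrak c_G(F)$ as above and an element $\kappa$ arises from exactly one datum, and from exactly $|\mathrm{Out}(G')|$ stable classes $x'$. This is [Ko86, Lemma 9.7], which for strongly regular elements is a statement about embeddings of tori. Summing gives the theorem. ∎

### 6.2. The split case: a local-global argument

Let $F$ be $p$-adic and $E=F\times F$, with $\tau\mapsto1$. Then $X=G$. Let $\Delta^{\rm LS}$ be the Langlands–Shelstad factor without $\Delta_{\mathrm{IV}}$, attached to a $z$-pair with group $G_1'$. Let $G'_{\rm sc}$ be the derived group of $G_1'$.

**Proposition 6.2.1.** *Up to a constant, $\nu=\Delta^{\rm LS}/\Delta$ is a character of $G_1'(F)$.*

*Proof.* By (L2), assume that $G$ is quasi-split, and normalize both factors by one pinning. The quotient $\nu$ is a stably invariant function on the $G$-regular elements of $G_1'(F)$.

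We first show, over any local field, that $\nu$ is a character on each maximal torus. Fix $T$ and a regular $Y\in\mathfrak t(F)$, and use the $a$-data $a^Y$. Then $\Delta^{\rm LS}$ is the product of $\Delta_{\mathfrak g}(Y',Y)$, a character, and
$$\Delta_{\rm II}(x)=\prod_\alpha\chi_\alpha\!\left(\frac{\alpha(x)-1}{\alpha(Y)}\right).$$
The product runs over the $\Gamma$-orbits of roots outside $G'$.

By Hilbert's Theorem 90, choose a $\Gamma$-equivariant family $(\delta_\alpha)$ with $\delta_\alpha/\delta_{-\alpha}=\alpha(x)$. Put $b_\alpha=(\delta_\alpha-\delta_{-\alpha})/\alpha(Y)$. Then
$$\frac{a_\alpha(y)}{\alpha(Y)}=b_\alpha\cdot\frac{\alpha(y)}{\delta_\alpha},\qquad\frac{\alpha(x)-1}{\alpha(Y)}=\frac{b_\alpha}{\delta_{-\alpha}}.$$
So $C(x,Y)$ is the sum of two torsors. The first is glued by the elements $\alpha^\vee(b_\alpha)$, and its pairing with $s$ is $\prod_\alpha\chi_\alpha(b_\alpha)$ [LS87, Lemma 3.2.D]. The second is glued by the elements $\alpha^\vee(\alpha(y)/\delta_\alpha)$ and by $M$, and its class is multiplicative in $(x,\delta)$. Thus $\nu$ is multiplicative in $(x,\delta)$ and independent of $\delta$, as required.

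By Theorem 4.3.1 and [LS90, Theorem 1.6.A], $\nu$ extends continuously to $G_1'(F)$ and depends only on semisimple parts. Over $\mathbb C$ it is given by a Weyl-invariant character of a connected torus, and is therefore a character of $G_1'(\mathbb C)$.

Now globalize the data over a totally complex number field $k$. We require two places with completion $F$ at which the decomposition group is the whole Galois group of the splitting field; compare [Li14, Proposition 8.4.1]. Let $u$ be one of them. Choose a global $z$-pair, which is harmless because changing the $z$-pair changes $\nu$ by a character.

For almost all $v$, both factors satisfy the fundamental lemma for the unit, so $\nu_v=1$ on $G_1'(\mathfrak o_v)$. Hence $\nu_{\mathbb A}=\prod_v\nu_v$ is continuous. By the two product formulas, it equals $1$ on the regular rational points. Multiplicativity on tori extends this to all of $G_1'(k)$.

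For $\gamma\in G_1'(k)$, the function $g\mapsto\nu_{\mathbb A}(\gamma g)$ therefore equals $1$ on $G'_{\rm sc}(k)G'_{\rm sc}(k_\infty)$. By strong approximation it equals $1$ on $G'_{\rm sc}(\mathbb A_k)$. So $\nu_u$ is constant on $\gamma G'_{\rm sc}(F)$.

The elements $\gamma$ are dense in $G_1'(F)$ [KR00, Lemma 1]. Hence $\nu_u$ factors through $G_1'(F)/G'_{\rm sc}(F)$. The torus of a rational Borel pair maps onto this quotient, and $\nu_u$ is a character on that torus. So $\nu_u$ is a character. ∎

After twisting the $z$-pair by this character, our transfer at a split finite place is the usual endoscopic transfer.
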